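\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rmq}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\mc}{\mathcal}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\En}{En}
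\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{From Kac's collision model to the Navier--Stokes equations at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a three-dimensional gas of particles which fly freely and undergo Kac's random elastic collisions, at a rate decaying like the power $-p$ of their distance, $5<p<6$. The density and the collision rate are fixed, and only the size $L$ of the container tends to infinity. We prove that, on times of order $L^2$, a velocity field of order $1/L$ follows the incompressible Navier--Stokes equations as long as their solution is smooth. The viscosity is given by a cell problem for the infinite gas, and is strictly larger than the one predicted by Boltzmann's equation. To our knowledge, such a limit for a fixed microscopic dynamics was known only for lattice gases. The difficulty is that no randomness acts on the positions. We overcome it by a multiscale estimate which only moves velocities, and by a uniqueness theorem for the degenerate cell problem.
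\end{abstract}

\section*{Introduction}

Hilbert's sixth problem asks how the equations of fluids come out of the motion of colliding molecules. Kac~\cite{Kac} proposed to approach kinetic theory by making the collisions random. The usual road from such a model to a fluid has two stages: a mean field limit, which gives the Boltzmann equation, then a limit of frequent collisions.

Our starting point is the work of Peyre~\cite{Peyre}, who makes the first stage quantitative for a spatially homogeneous Maxwellian gas. His constants grow exponentially with the number of collisions per particle. For homogeneous gases, bounds uniform in time have since been obtained~\cite{MM,Hey}. But a fluid is not homogeneous, and in a given gas the number of molecules within collision range does not tend to infinity. What is large is the container. So one would like to \emph{fix} the microscopic dynamics, and to obtain a viscous fluid by a mere change of scale.

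We do this for a gas of free particles with Kac's collisions. Put such a gas in a torus of side $L$, at unit density and temperature, with mean velocity $L^{-1}U_0(x/L)$. We prove that at time $L^2t$, when each particle has collided about $L^2$ times, the mean velocity is $L^{-1}U(t,x/L)$ to leading order, where
\[ \partial_tU+U\cdot\nabla U+\nabla\pi=\nu\Delta U,\qquad \dv U=0,\qquad U(0)=U_0 . \]
The constant $\nu$ depends only on the collision rate, and the result holds on any interval where $U$ is smooth. No kinetic equation is used on the way. The precise statement is Theorem~\ref{main}.

Section~\ref{s:model} presents the model and Section~\ref{s:fluc} gives a priori estimates. In Section~\ref{s:flows} we extract a limit which describes the deviation from local equilibrium. In Section~\ref{s:dyn} we find the equation satisfied by this limit, and in Section~\ref{s:cell} we show that the equation determines it. These results are put together in Section~\ref{s:disc}, where we also discuss earlier work and the origin of our tools.

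We use the following notation.
\begin{itemize}
\item $\la x\ra=(1+|x|^2)^{1/2}$, and $Q_\ell$ is the cube of side $\ell$ centered at $0$.
\item $M$ is the standard Gaussian density on $\RR^3$. We write $z=(x,v)$ and $\mm(\mathrm{d}z)=M(v)\dd x\dd v$. A function of $v$ is \emph{centered} if its integral against $M$ vanishes.
\item $\sum_{\ii}$ is a sum over ordered tuples $\ii=(i_1,\dots,i_k)$ of distinct particles.
\item $N_\Lambda$ is the number of particles in $\Lambda$. A function $w$ of the configuration is \emph{local} if it depends only on the particles in a fixed ball. Its translate $\tau_xw$ is obtained by replacing each position $x_i$ by $x_i-x$.
\item $K_0$ is a fixed smooth, even, compactly supported probability density on $\RR^3$.
\item $R=(\log L)^2$. A particle is \emph{fast} if $|v_i|>R$. For a centered polynomial $\phi$ we set $\phi^R=(\phi-\text{const})\1_{|v|\leq R}$, the constant being chosen so that $\phi^R$ is centered. This constant is $O(L^{-\infty})$, that is, smaller than any power of $L$.
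\item The constants $c,C>0$ do not depend on $L$, and $o(\cdot)$ refers to $L\to\infty$.
\end{itemize}

\section{The model}\label{s:model}

\subsection{The microscopic model}

A configuration is a finite set of particles $z_i=(x_i,v_i)\in\TT_L\times\RR^3$, where $\TT_L=(\RR/L\mathbb Z)^3$. Each particle moves in a straight line. The pair $\{i,j\}$ collides at rate $a_{ij}=a(x_i-x_j)$, where $x_i-x_j$ is the shortest vector between the two points. Here $a$ is a radial function on $\RR^3$, independent of $L$, such that
\begin{equation}\label{hyp-a}
c\la x\ra^{-p}\leq a(x)\leq C\la x\ra^{-p}\qquad\text{for some } p\in(5,6).
\end{equation}
A collision leaves the positions unchanged and replaces the two velocities by
\[ \frac{v_i+v_j}{2}\pm\frac{|v_i-v_j|}{2}\,\varsigma , \]
with $\varsigma$ uniform on the unit sphere. This is the collision rule called the ``Kac'' model in~\cite{Peyre}. Let $\Pi_{ij}$ denote the average over $\varsigma$, and put $\nabla_{ij}=1-\Pi_{ij}$. The generator is
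\begin{equation}\label{gen}
\mc L=\mc A+\mc S,\qquad \mc A=\sum_iv_i\cdot\nabla_{x_i},\qquad \mc S=-\sum_{i<j}a_{ij}\nabla_{ij}.
\end{equation}
The exchange of $v_i$ and $v_j$ is denoted by $\sigma_{ij}$. It satisfies $\Pi_{ij}\sigma_{ij}=\sigma_{ij}\Pi_{ij}=\Pi_{ij}$.

\begin{Rmq}
The condition $p>5$ means that $\int a(x)|x|^2\dd x<\infty$, so that collisions transport momentum diffusively. We work at unit density and temperature. Other values reduce to these by a change of units, which preserves the class~\eqref{hyp-a}.
\end{Rmq}

\subsection{The macroscopic model}

The macroscopic equations are, on the unit torus $\TT=\TT_1$,
\begin{equation}\label{NS}
\partial_tU+U\cdot\nabla U+\nabla\pi=\nu\Delta U,\qquad \dv U=0 .
\end{equation}
Until Section~\ref{s:disc}, $U$ may be any smooth divergence-free field on $[0,T]\times\TT$. Let $\mu^U_t$ be the law of the Poisson process with intensity
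\[ M\big(v-L^{-1}U(t,x/L)\big)\dd x\dd v . \]
The gas starts from $\mu_0^U$. We denote by $\PP_t$ its law at the microscopic time $L^2t$, and by $\EE_t$ the corresponding expectation. With $H$ the relative entropy, our aim is to show that
\[ h_L(t)=L^{-1}H(\PP_t\,|\,\mu_t^U) \]
tends to $0$. This is the relevant normalization, since the relative entropy of the laws attached to two different fields is of order $L$.

\subsection{Conservation laws, entropy production}

The number of particles, the momentum and the energy are conserved. The Poisson process $\mu$ with intensity $\mm$ is invariant, $\mc A$ is antisymmetric in $L^2(\mu)$, and the $\Pi_{ij}$ are orthogonal projections. We also write $\mu$ for the Poisson process with intensity $\mm$ in the whole space, and $\EE$ for expectation under $\mu$. Set
\[ \mc E(f)=\EE\sum_{i<j}a_{ij}(\nabla_{ij}f)^2,\qquad f_t=(\mathrm d\PP_t/\mathrm d\mu)^{1/2}. \]
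The $H$-theorem reads
\begin{equation}\label{Hthm}
H(\PP_t|\mu)+4L^2\int_s^t\mc E(f_{t'})\dd t'\leq H(\PP_s|\mu)\qquad(s\leq t).
\end{equation}
The semigroup is also a contraction of $L^2(\mu)$. A direct computation at $t=0$ therefore gives
\begin{equation}\label{apriori}
H(\PP_t|\mu)\leq CL,\qquad \EE f_t^4\leq e^{CL},\qquad \int_0^T\mc E(f_t)\dd t\leq \frac CL .
\end{equation}

We use the spectral gap of Kac's model~\cite{CGL,Cap}: for $n\geq2$, the uniform law on the set of $(v_1,\dots,v_n)\in\RR^{3n}$ with given momentum and energy satisfies
\[ \Var f\leq \frac Cn\sum_{i<j}\|\nabla_{ij}f\|_2^2 , \]
with an absolute constant $C$. For a cube $\Lambda$ of side $\ell\geq1$, let $\Pi_\Lambda$ be the operator which averages the velocities of the particles in $\Lambda$ over this uniform law. Let $\mc E_\Lambda$ be the part of $\mc E$ due to the pairs in $\Lambda$. By~\eqref{hyp-a},
\begin{equation}\label{gap}
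\EE\big[N_\Lambda(f-\Pi_\Lambda f)^2\big]\leq C\ell^p\,\mc E_\Lambda(f).
\end{equation}

\section{Control of fluctuations}\label{s:fluc}

\subsection{Transfer from equilibrium}

The estimates of this subsection and the next are uniform in $t\in[0,T]$. For a random variable $Y$, and for $\mu'=\mu$ or $\mu'=\mu_t^U$, we have the entropy inequality
\begin{equation}\label{ent}
\EE_tY\leq H(\PP_t|\mu')+\log\EE_{\mu'}e^Y .
\end{equation}
By~\eqref{apriori}, $\PP_t(E)\leq e^{CL}\mu(E)^{1/2}$ for any event $E$. Hence, for $Y\geq0$,
\begin{equation}\label{renyi}
(\EE_tY^2)^{1/2}\leq C\big(L+\log\EE e^Y\big).
\end{equation}
An event is \emph{negligible} if its $\mu$-probability is at most $\exp(-L^{1+c})$. Such an event contributes $O(L^{-\infty})$ to $\EE_tY$ whenever $|Y|$ is bounded by a polynomial in $L$ and $\sum_i\la v_i\ra^2$.

Suppose that each $Y_x$, $x\in\TT_L$, depends only on the particles in $x+A$, where $A$ is a finite union of cubes. Finner's generalization of H\"older's inequality~\cite{Fin} gives, for any Poisson law $\mu'$,
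\begin{equation}\label{finner}
\log\EE_{\mu'}\exp\Big(\frac1{|A|}\int Y_x\dd x\Big)\leq\frac1{|A|}\int\log\EE_{\mu'}e^{Y_x}\dd x .
\end{equation}

\begin{Lem}\label{crowd}
Fix $r,c_0>0$. Let $e_x=\sum_{|x_i-x|\leq r}\la v_i\ra^2$, $n_x=\sum_{|x_i-x|\leq r}\la v_i\ra$ and $D_x=\{e_x>c_0R\}$. Then
\begin{gather*}
\EE_t\int e_x^2\1_{D_x}\dd x\leq CL^2,\qquad \EE_t\int n_x\1_{D_x}\dd x=o(L),\\
\EE_t\int e_x\1_{D_x}\dd x\leq CLh_L(t)+o(1).
\end{gather*}
\end{Lem}
\begin{proof}
Under $\mu$ and $\mu_t^U$, the variable $e_x$ has some exponential moment and $n_x$ has all of them. So $\exp(ce_x\1_{D_x})$ and $\exp(\lambda n_x\1_{D_x})$ have expectation $1+O(L^{-\infty})$, for small $c$ and any fixed $\lambda$. The last two claims follow from \eqref{ent} and~\eqref{finner}. For the first one, note that $\sup_xe_x\1_{D_x}\leq C\int\tilde e_x\1_{\tilde e_x>c_0R}\dd x$, where $\tilde e$ is defined with the radius $r+1$. Then use \eqref{renyi} and~\eqref{finner}.
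\end{proof}

\begin{Lem}\label{LLN}
Suppose that $Y_x$ depends only on the particles in $x+A$.
\begin{enumerate}
\item If $|Y_x|\leq1$, then $\big|\int(\EE_t-\EE)Y_x\dd x\big|\leq C|A|^{1/2}L^2$.
\item If $A=Q_{2r}\cup(y+Q_{2r})$ and $|Y_x|\leq(1+e_x+e_{x+y})^2$, the same quantity is at most $R^CL^2$, uniformly in $y$.
\end{enumerate}
\end{Lem}
\begin{proof}
For the first point, apply \eqref{ent}, \eqref{finner} and Hoeffding's lemma to $\pm\lambda(Y_x-\EE Y_x)$, and optimize in $\lambda$. For the second, use the first point where $e_x,e_{x+y}\leq R$, and Lemma~\ref{crowd} elsewhere.
\end{proof}

\begin{Lem}\label{squares}
Suppose that $Y_x$ depends only on the particles in $x+Q_{8\ell}$, and that $\mu(|Y_x|>s)\leq C\exp(-\ell^3s^2/\sigma^2)$ for all $s>0$. Then
\[ \EE_t\int Y_x^2\dd x\leq C\sigma^2(L^3\ell^{-3}+L). \]
If the tail bound holds under $\mu^U_t$ instead, the same is true with $Lh_L(t)$ in place of the last $L$.
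\end{Lem}
\begin{proof}
The variable $\exp(\ell^3Y_x^2/2\sigma^2)$ has bounded expectation. Apply \eqref{finner} and~\eqref{ent}.
\end{proof}

\subsection{Mesoscopic averages}

Let $\ell_1$ be the power of two in $[L^{4/p},2L^{4/p})$. Since $p<6$,
\begin{equation}\label{ell1}
\ell_1^3\geq L^{2+c},\qquad \ell_1^{p-3}\leq L^{2-c}.
\end{equation}
From now on $\psi$ denotes a smooth real function on $[0,T]\times\TT$. Inside an integral over $\TT_L$ it stands for $\psi(t,x/L)$.

Let $Y\in L^2(\mu)$ be local with $\EE Y=0$, and put $\sigma^2(Y)=\int\EE[Y\tau_xY]\dd x$. Let $Y^L$ be local, with a range independent of $L$, and such that $|Y^L|\leq R^C$ and $\|Y^L-Y\|_{L^2(\mu)}=O(L^{-\infty})$. Let $\phi$ be a centered polynomial. We define
\[ [\psi Y]_x=\ell_1^{-3}\int_{x+Q_{\ell_1}}\psi\,\tau_yY^L\dd y,\qquad
[\phi]_x=(2\ell_1)^{-3}\sum_i(\1_{Q_{2\ell_1}}*K_0)(x_i-x)\,\phi^R(v_i). \]
Finally, $\bar\phi_x$ is the mean of $\phi^R(v_i)$ over the particles in $x+Q_{2\ell_1}$.

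\begin{Cor}\label{meso}
For each $x$, these three variables are at most $L^{-1/2}$ in absolute value outside a negligible event. Moreover, with $C$ independent of $Y$ and $\psi$,
\begin{gather}
\EE_t\int[\psi Y]_x^2\dd x\leq C\|\psi(t)\|_\infty^2\,\sigma^2(Y)L+o(L),\qquad
\EE_t\int[\phi]_x^2\dd x\leq C_\phi L+o(L),\label{meso1}\\
\EE_t\int\Big((\bar\phi_x-[\phi]_x)^2+(\mc A[\phi]_x)^2\Big)\dd x=o(L).\label{meso2}
\end{gather}
If the variables in~\eqref{meso1} are centered under $\mu_t^U$, the main terms on the right can be multiplied by $h_L(t)$.
\end{Cor}
\begin{proof}
Cut $x+Q_{\ell_1}$ into cubes of a large fixed side $n$. They fall into eight classes, and the cubes of one class give independent contributions. Put $\sigma_n^2=n^{-3}\Var\int_{Q_n}\tau_yY\dd y$, which tends to $\sigma^2(Y)$. After removal of a mean $O(L^{-\infty})$, Bernstein's inequality gives
\[ \mu\big(|[\psi Y]_x|>s\big)\leq16\exp\Big(-\frac{c\,\ell_1^3s^2}{\|\psi(t)\|_\infty^2\sigma_n^2+o(1)+R^Cs}\Big) \]
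with an absolute constant $c$. By~\eqref{ell1}, this event is negligible for $s=L^{-1/2}$. Apply Lemma~\ref{squares} to $|[\psi Y]_x|\wedge L^{-1/2}$, then let $n\to\infty$.

The variable $[\phi]_x$ is treated in the same way, by Bernstein's inequality for Poisson sums. The ratio $N_{x+Q_{2\ell_1}}/(2\ell_1)^3$ is $1+O(L^{-1/2})$ outside a negligible event. Up to this ratio, the variables in~\eqref{meso2} are Poisson sums of mean zero over a layer of volume $O(\ell_1^2)$. For them the denominator in Bernstein's inequality is $R^C(\ell_1^{-1}+s)$, which is $o(1)$ for $s\leq L^{-1/2}$. This gives~\eqref{meso2}. The last claim follows from the second part of Lemma~\ref{squares}.
\end{proof}

\subsection{Fast particles}

\begin{Lem}\label{fast}
Let $V=\sum_i|v_i|^2\1_{|v_i|>R}$. Then $\int_0^T\EE_tV\dd t\leq L^{1-c}$ for large $L$.
\end{Lem}
\begin{proof}
By~\eqref{renyi}, $\EE_tV^2\leq CL^2$. So it is enough to prove that $\int_0^T\PP_t(V>0)\dd t\leq L^{-c}$.

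Tile $\TT_L$ by cubes of side $\ell\asymp L^{2/p}$. Let $\mc F$ be the $\sigma$-field generated by the positions and by the momenta and energies of the cubes. Let $\Omega\in\mc F$ be the event that every cube $\Lambda$ has $\ell^3/2\leq N_\Lambda\leq2\ell^3$ and $\sum_{x_i\in\Lambda}|v_i|^2\leq4N_\Lambda$. Its complement is negligible, since $6/p>1$.

On $\Omega$, the Gaussian tail of the coordinates of a sphere gives $\mu(V>0\,|\,\mc F)\leq CL^3e^{-cR^2}$. Given $\mc F$ the cubes are independent, so \eqref{gap} tensorizes. Writing $f_t=(f_t-\EE[f_t|\mc F])+\EE[f_t|\mc F]$, we get
\[ \PP_t(\{V>0\}\cap\Omega)\leq C\ell^{p-3}\mc E(f_t)+CL^3e^{-cR^2}. \]
By~\eqref{apriori}, the time integral is $O(L^{1-6/p})$.
\end{proof}

\section{Flows}\label{s:flows}

\subsection{Why flows?}

The viscous stress is of order $L^{-2}$ per unit volume, whereas Lemma~\ref{LLN} only has precision $L^{-1}$. The missing factor comes from the entropy production, for observables of the following form.

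A \emph{flow} is a family $\zeta_{ij}=\zeta_{ji}$ of functions of the configuration, indexed by its pairs of particles, with $\Pi_{ij}\zeta_{ij}=0$. We set
\[ \dv\zeta=\sum_{i<j}a_{ij}\zeta_{ij},\qquad \En\zeta=\frac12\sum_{i<j}a_{ij}\big(\zeta_{ij}^2+\Pi_{ij}\zeta_{ij}^2\big). \]
The function $\zeta_{ij}$ is orthogonal to $(\Pi_{ij}f_t)^2$, and $f_t^2-(\Pi_{ij}f_t)^2=(f_t+\Pi_{ij}f_t)\nabla_{ij}f_t$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{basic}
|\EE_t\dv\zeta|\leq2\,\mc E(f_t)^{1/2}(\EE_t\En\zeta)^{1/2}.
\end{equation}

\subsection{Definition of the limit flow}

Let $\mc H$ be the Hilbert space of translation covariant flows on configurations of the whole space, with norm
\[ \|\zeta\|^2=\frac12\,\EE\sum_{i\neq j,\ x_i\in Q_1}a_{ij}\zeta_{ij}^2 . \]
Let $\mc H_0$ consist of the bounded flows which, for some $r$, vanish for $|x_i-x_j|>r$ and depend only on the particles within distance $r$ of $\{x_i,x_j\}$. It is dense in $\mc H$. Call \emph{simple} a finite sum $\zeta'$ of products $\psi\otimes\zeta$ with $\zeta\in\mc H_0$. It defines a time-dependent flow $\zeta'^L$ on $\TT_L$, each product being replaced by $\frac12(\psi(t,x_i/L)+\psi(t,x_j/L))\zeta_{ij}$.

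\begin{Def}
A family of time-dependent flows $\zeta^L$ on $\TT_L$ is \emph{tame} if $\zeta^L_{ij}$ depends only on the particles within a fixed distance of $\{x_i,x_j\}$, and
\[ |\zeta^L_{ij}|\leq R^C\la x_i-x_j\ra(\la v_i\ra+\la v_j\ra). \]
It \emph{converges} to $\zeta\in L^2([0,T]\times\TT;\mc H)$ if, for every simple $\zeta'$,
\[ L^{-3}\int_0^T\EE\En(\zeta^L-\zeta'^L)\dd t\longrightarrow\iint\|\zeta-\zeta'\|^2 . \]
\end{Def}
Here and below $\iint$ is the integral over $[0,T]\times\TT$. Convergence involves only the Poisson law $\mu$. In all our uses it follows from dominated convergence.

\begin{Pro}\label{limit}
Every sequence $L\to\infty$ has a subsequence along which the following holds, for some $\xi\in L^2([0,T]\times\TT;\mc H)$. We write $\xi^\psi=\iint\psi\,\xi\in\mc H$.
\begin{enumerate}
\item If $\zeta^L$ is tame and converges to $\zeta$, then $L^{-1}\int_0^T\EE_t\dv\zeta^L\dd t\to\iint\la\xi,\zeta\ra$.
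\item For smooth $\vartheta(t)>0$, $\iint\vartheta\|\xi\|^2\leq\liminf4L\int_0^T\vartheta\,\mc E(f_t)\dd t$.
\item Let $\Lambda=Q_n$, with $n$ a power of two. There is a function $G^\psi_\Lambda\in L^2(\mu)$ of the particles in $\Lambda$, with $\Pi_\Lambda G_\Lambda^\psi=0$, which has the following property. Let $w^L_{t,x}$ be functions of the particles in $\Lambda$, with $|w^L_{t,x}|\leq R^C$ and $\Pi_\Lambda w^L_{t,x}=0$. If $w^L_{t,x}-\psi(t,x/L)w\to0$ in $L^2(\mu)$, uniformly in $(t,x)$, then
\[ L^{-1}\int_0^T\!\!\int\EE_t\,\tau_xw^L_{t,x}\dd x\dd t\longrightarrow\EE[G_\Lambda^\psi w]. \]
\item For $x_i,x_j\in\Lambda$, $\nabla_{ij}G^\psi_\Lambda$ is the conditional expectation of $\xi^\psi_{ij}$ given the particles in $\Lambda$. In particular $\mc E_\Lambda(G^\psi_\Lambda)\leq n^3\|\xi^\psi\|^2$.
\end{enumerate}
\end{Pro}
\begin{proof}
For a tame flow, the pairs with $x_i\in x+Q_1$ and $x_j\in x+y+Q_1$ contribute at most $R^C\la y\ra^{2-p}e_xe_{x+y}$ to $\En\zeta^L$. Since $p>5$, Lemma~\ref{LLN} gives $(\EE_t-\EE)\En\zeta^L=o(L^3)$. So by~\eqref{basic},
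\[ \Big|L^{-1}\!\int\vartheta\,\EE_t\dv\zeta^L\dd t\Big|^2\leq\Big(4L\!\int\vartheta\,\mc E(f_t)\dd t\Big)\Big(L^{-3}\!\int\vartheta\,\EE\En\zeta^L\dd t+o(1)\Big). \]
The first factor is bounded by~\eqref{apriori}. A diagonal extraction over a countable dense set of simple flows, followed by the Riesz theorem, gives the first two points.

The proof of~\eqref{basic} also works with $\Pi_{x+\Lambda}$ in place of $\Pi_{ij}$. By~\eqref{gap}, $\int\|f-\Pi_{x+\Lambda}f\|_2^2\dd x\leq C_n\mc E(f)$. With Lemma~\ref{LLN}, the square of the left-hand side in the third point is therefore at most $C_nL^{-3}\int_0^T\!\int\EE(w^L_{t,x})^2\dd x\dd t+o(1)$. A further extraction and the Riesz theorem give $G^\psi_\Lambda$, for all $\psi$ at once.

Let $\zeta$ be a bounded flow which is carried by the pairs in $\Lambda$, depends only on the particles in $\Lambda$, and vanishes for large $N_\Lambda$. Apply the first point to $\int\psi\,\tau_x\zeta\dd x$, and the third to $w=\dv\zeta$. We obtain $\EE\sum a_{ij}\xi^\psi_{ij}\zeta_{ij}=\EE\sum a_{ij}(\nabla_{ij}G_\Lambda^\psi)\zeta_{ij}$. This is the last point.
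\end{proof}

We fix such a subsequence. For a continuous vector field $\varphi$ on $\TT$, let
\[ u_t^L(\varphi)=L^{-2}\,\EE_t\sum_i\varphi(x_i/L)\cdot v_i . \]
By~\eqref{ent}, $u_t^L(\varphi)\leq C+L^2\int_\TT(e^{|\varphi|^2/2L^2}-1)$. So the $u_t^L$ are bounded measures. After one more extraction they converge weakly on $[0,T]\times\TT$ to some $u\in L^\infty_tL^2_x$. Computing the density of $\mu_t^U$ and using Lemma~\ref{LLN}, we find
\begin{equation}\label{hL}
h_L(t)=L^{-1}H(\PP_t|\mu)-u_t^L(U(t))+\tfrac12\|U(t)\|_2^2+o(1),
\end{equation}
uniformly in $t$. In particular $h_L$ is bounded.

For a power of two $\ell$, and $\Lambda=Q_{2\ell}$, set $G^\ell=G^\psi_\Lambda\1_{N_\Lambda\geq\ell^3}$. By \eqref{gap} and Proposition~\ref{limit},
\begin{equation}\label{Gbounds}
\mc E_\Lambda(G^\ell)\leq C\ell^3,\qquad\|G^\ell\|_2^2\leq C\ell^p,\qquad\|G^\psi_\Lambda\|_2^2\leq C\ell^{p+3}.
\end{equation}
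For a local function $w$ we define, when the limit along powers of two exists,
\begin{equation}\label{defT}
\mc T_\psi(w)=\lim_{\ell\to\infty}\ell^{-3}\,\EE\Big[G^\ell\int_{Q_\ell}\tau_yw\dd y\Big].
\end{equation}

\section{Dynamic control}\label{s:dyn}

The goal of this section is to compute the limit of
\[ \mc I_L(w)=L^{-1}\int_0^T\!\!\int\psi\,\EE_t\,\tau_xw\dd x\dd t . \]
By Lemma~\ref{fast}, changing $w$ by at most $R^C\sum_{|x_i|\leq r}|v_i|\1_{|v_i|>R}+O(L^{-\infty})$ changes $\mc I_L(w)$ by $o(1)$. We then say that the two observables are \emph{equivalent}.

\subsection{A multiscale estimate}

\begin{Def}
An \emph{elementary observable} is a local function
\[ w=\sum_{\ii}c_{\ii}\,\phi_1(v_{i_1})\cdots\phi_m(v_{i_m}),\qquad m\geq1, \]
with the following properties. The $\phi_s$ are centered polynomials. The coefficient $c_\ii$ is a function of $(x_{i_1},\dots,x_{i_m})$ and of the other positions in a ball of radius $r$ about $0$. It vanishes unless these $m$ particles lie in the ball. It is bounded by a polynomial in the number $N_r$ of particles in the ball. We put $\mathsf c=\sum_\ii c_\ii$, and if $m=1$ we require $\EE\mathsf c=0$.

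A \emph{truncation} $w^L$ of $w$ is obtained by replacing $\phi_s$ by $\phi_s^R$, and $c_\ii$ by coefficients $c_\ii^L$ of the same kind. These must obey a polynomial bound uniform in $L$, equal $c_\ii$ when $N_r\leq cR$, and satisfy $\sum_\ii|c^L_\ii|\leq R^C$. We put $\mathsf c^L=\sum_\ii c_\ii^L$.
\end{Def}

\begin{Pro}\label{multi}
For an elementary $w$, the limit $\mc T_\psi(w)$ exists, and
\[ \mc I_L(w^L)=\mc T_\psi(w)+L^{-1}\int_0^T\EE_t\mc Q\dd t+o(1), \]
where
\[ \mc Q=\begin{cases}\int[\psi\mathsf c]_x[\phi_1]_x\dd x&\text{if }m=1,\\[2pt]
(\EE\mathsf c)\int\psi\,[\phi_1]_x[\phi_2]_x\dd x&\text{if }m=2,\\[2pt] 0&\text{if }m\geq3.\end{cases} \]
\end{Pro}
\begin{proof}
We shuffle the velocities in larger and larger cubes, leaving the positions alone. For a power of two $\ell\geq2r$, put
\[ W_{x,\ell}=\int_{x+Q_\ell}\psi\,\tau_yw^L\dd y,\qquad\Sigma_{x,\ell}=\int_{x+Q_\ell}\psi\,\tau_y\mathsf c^L\dd y . \]
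Let $I_{x,n}$ be the set of particles in $x+Q_n$. For a set $I$ of particles, let $S(I)$ be the mean of $\prod_s\phi_s^R(v_{i_s})$ over the tuples of distinct elements of $I$, or $0$ if there is none. The average of $W_{x,\ell}$ over all permutations of the velocities in $I_{x,2\ell}$ is $\Sigma_{x,\ell}S(I_{x,2\ell})$. Set
\[ \mc W_\ell=\ell^{-3}\int\Sigma_{x,\ell}\,S(I_{x,2\ell})\dd x . \]

\emph{Step 1: a fixed scale.} We have $\int\psi\,\tau_xw^L\dd x=\ell^{-3}\int W_{x,\ell}\dd x$. Let $\Lambda=Q_{2\ell}$ and $W=\int_{Q_\ell}\tau_yw\dd y$, and let $\widehat W$ be the average of $W$ over the permutations of the velocities in $\Lambda$. By the third point of Proposition~\ref{limit},
\[ \mc I_L(w^L)-L^{-1}\int_0^T\EE_t\mc W_\ell\dd t\longrightarrow\ell^{-3}\,\EE\big[G_\Lambda^\psi(W-\widehat W)\big]. \]
Since the $\phi_s$ are centered, the second moment of $\widehat W$ given the positions is at most $CN_\Lambda^{-m}(\int_{Q_\ell}\tau_y\mathsf c\dd y)^2$. The last square has mean $O(\ell^6)$, and $O(\ell^3)$ if $m=1$. Hence $\|\widehat W\1_{N_\Lambda\geq\ell^3}\|_2\leq C$. Also $\mu(N_\Lambda<\ell^3)\leq e^{-c\ell^3}$. By~\eqref{Gbounds}, the above limit equals
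\begin{equation}\label{step1}
\ell^{-3}\,\EE[G^\ell W]+O(\ell^{(p-6)/2}).
\end{equation}

\emph{Step 2: doubling the scale.} Cutting $Q_{2\ell}$ into eight cubes shows that $\mc W_\ell-\mc W_{2\ell}$ is the mean over $e\in\{\pm1\}^3$ of
\[ \ell^{-3}\int\Sigma_{x,\ell}\big(S(I')-S(I)\big)\dd x,\qquad I'=I_{x,2\ell}\subset I=I_{x-e\ell/2,\,4\ell}. \]
Let $N'\leq N$ be the cardinalities of $I'$ and $I$. We may assume $N'\geq m$, since otherwise $\Sigma_{x,\ell}=0$. Note that $|\Sigma_{x,\ell}|\leq R^CN'$.

Let $J_l$ be the set of tuples of distinct particles with $i_1,\dots,i_l\in I$ and $i_{l+1},\dots,i_m\in I'$. Let $S_l$ be the mean of $\prod_s\phi_s^R(v_{i_s})$ over $J_l$, so that $S_0=S(I')$ and $S_m=S(I)$. Choose $\ii$ uniformly in $J_{l-1}$, then $j$ uniformly in $I\setminus\{i_{l+1},\dots,i_m\}$. Applying the transposition of $i_l$ and $j$ to the entries of $\ii$ gives a uniform element of $J_l$. Therefore
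\[ S_{l-1}-S_l=\frac1{N'(N-m+l)}\sum_{i\in I',\ j\in I\setminus\{i\}}(1-\sigma_{ij})\Psi^l_{ij}, \]
where $\Psi_{ij}^l$ is the mean of $\1_{j\notin\{i_{l+1},\dots,i_m\}}\prod_s\phi_s^R(v_{i_s})$ over the $\ii\in J_{l-1}$ with $i_l=i$.

Each term of this sum is killed by $\Pi_{ij}$, and $a_{ij}\geq c\ell^{-p}$ on $I$. So $\Sigma_{x,\ell}(S(I')-S(I))=\dv\zeta^x$ for a flow $\zeta^x$ carried by the pairs of $I$, with $\En\zeta^x\leq C\ell^pZ_x$ and
\[ Z_x=\frac{\Sigma_{x,\ell}^2}{N'^2}\cdot\frac1{N'N}\sum_{l,i,j}(1+\sigma_{ij}+\Pi_{ij})\big[(\Psi^l_{ij})^2\big]\leq R^C . \]
A given pair belongs to $I$ for a set of $x$ of volume $O(\ell^3)$. Hence $\En(\ell^{-3}\int\zeta^x\dd x)\leq C\ell^{p-3}\int Z_x\dd x$. By \eqref{basic} and~\eqref{apriori},
\begin{equation}\label{step2}
\Big(L^{-1}\int_0^T|\EE_t(\mc W_\ell-\mc W_{2\ell})|\dd t\Big)^2\leq C\ell^{p-3}\sup_{t,e}\,L^{-3}\int\EE_tZ_x\dd x .
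\end{equation}

Suppose first that $\ell\leq L^{1/5}$. If $m=1$, then $\EE\Sigma_{x,\ell}^2\leq C\ell^3$. If $m\geq2$, then $\EE\Sigma_{x,\ell}^2\leq C\ell^6$, and the second moment of $\Psi_{ij}^l$ given the positions is at most $C/N'$. As $\mu(N'<\ell^3)\leq e^{-c\ell^3}$, in both cases $\EE Z_x\leq C\ell^{-3}$. By Lemma~\ref{LLN}, the right-hand side of~\eqref{step2} is at most
\[ C\ell^{p-6}+R^C\ell^{9/2}L^{-1}\leq C\ell^{p-6}+L^{-c}. \]

Suppose now that $L^{1/5}<\ell<\ell_1$. When $m\geq2$, we bound $\Psi^l_{ij}$ by summing first over one of its free indices. In all cases we get $Z_x\leq R^CY_x^2$, with
\[ Y_x=1\wedge\Big\{\1_{N'<\ell^3}+\ell^{-3}\Big(1+\1_{m=1}|\Sigma_{x,\ell}|+\sum_s\Big|\sum_{I'}\phi_s^R(v_i)\Big|+\sum_s\Big|\sum_I\phi_s^R(v_i)\Big|\Big)\Big\}. \]
By Bernstein's inequality, Lemma~\ref{squares} applies to $Y_x$ with $\sigma^2=R^C$. So the right-hand side of~\eqref{step2} is at most $R^C(\ell^{p-6}+\ell^{p-3}L^{-2})$. This is at most $L^{-c}$ by~\eqref{ell1}.

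Summing over the scales we find, for fixed $\ell$,
\begin{equation}\label{step2bis}
\limsup_{L\to\infty}L^{-1}\int_0^T|\EE_t(\mc W_\ell-\mc W_{\ell_1})|\dd t\leq C\ell^{(p-6)/2}.
\end{equation}

\emph{Step 3: the top scale.} Outside a negligible event,
\[ S(I_{x,2\ell_1})=\prod_s(\bar\phi_s)_x+O(R^C\ell_1^{-3}),\qquad\ell_1^{-3}\Sigma_{x,\ell_1}=\psi\,\EE\mathsf c+O(L^{-1/5}). \]
For $m=1$ the latter variable is $[\psi\mathsf c]_x$. Since $R^CL^3\ell_1^{-3}=o(L)$, Corollary~\ref{meso} gives $\EE_t|\mc W_{\ell_1}-\mc Q|=o(L)$.

By \eqref{step1} and~\eqref{step2bis}, all the limit points of $\mc I_L(w^L)-L^{-1}\int\EE_t\mc Q\dd t$ lie within $C\ell^{(p-6)/2}$ of $\ell^{-3}\EE[G^\ell W]$. This holds for every $\ell$, so both sequences converge to the same limit.
\end{proof}

\subsection{Dispersion}

We need a smooth cutoff for crowded configurations. Given $r_0$, let $\omega(x)=C\exp(-1/((r_0+1)^2-|x|^2))$ for $|x|<r_0+1$, and $\omega=0$ elsewhere, with $C$ such that $\omega\geq1$ for $|x|\leq r_0$. Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
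\begin{equation}\label{cutoff}
\chi=\chi_0\Big(R^{-1}\sum_j\omega(x_j)\Big).
\end{equation}
On the support of $\chi$ there are at most $2R$ particles in the ball of radius $r_0$. Moreover $|\nabla\omega|\leq C(R\omega+L^{-4})$. So $\sum_j|\nabla_{x_j}\chi|$ and $\sum_j|\nabla_{x_j}\nabla_{x_i}\chi|$ are bounded, unless the ball of radius $r_0+1$ holds more than $L^4$ particles. That event is negligible, and on it we replace the coefficients of our observables by $0$ after differentiating.

\begin{Lem}\label{disp}
Let $\mathsf c=\sum_\ii K(x_{i_1},\dots,x_{i_k})$, where $K\in C_c^\infty(\RR^{3k})$ has zero integral in each of its $k$ variables. Then, for any centered polynomial $\phi$,
\[ \int_0^T\EE_t\int[\psi\mathsf c]_x[\phi]_x\dd x\dd t=o(L). \]
\end{Lem}
\begin{proof}
If $k=1$, then $\sigma^2(\mathsf c)=0$ and \eqref{meso1} is enough. Let $k\geq2$. For large $n$, put $\mathsf c'=\sum_\ii K'(z_\ii)$, where
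\[ K'(\xx,\vv)=-\1_{|\vv|\leq n}\int_0^n(1-s/n)K(\xx+s\vv)\dd s . \]
Then $\mathsf c-\mc A\mathsf c'=\sum_\ii K''(z_\ii)$, with
\[ K''=\1_{|\vv|>n}K+\1_{|\vv|\leq n}\,\frac1n\int_0^nK(\xx+s\vv)\dd s . \]
This kernel has zero integral in each variable. So $\sigma^2(\mathsf c-\mc A\mathsf c')$ is at most a constant times the squared $L^2$ norm of $\int K''(x_1+y,\dots,x_k+y,\vv)\dd y$, positions being taken modulo common translations. For almost every $\vv$ the $v_j$ are not all equal, and the shift by $s\vv$ escapes to infinity in this quotient. Hence $\sigma^2(\mathsf c-\mc A\mathsf c')\to0$ as $n\to\infty$.

Fix $n$, take $r_0$ larger than the range of $\mathsf c'$, and use the truncation $\chi\mathsf c'$ of $\mathsf c'$. Let $\mc G=\int[\psi\mathsf c']_x[\phi]_x\dd x$. By Dynkin's formula and~\eqref{meso1}, $\int_0^T\EE_t\mc L\mc G\dd t=O(L^{-1})$.

Changing two velocities changes each factor in $\mc G$ by at most $R^C\ell_1^{-3}$, for $x$ in a set of volume $O(\ell_1^3)$. By Corollary~\ref{meso} it changes $\mc G$ by at most $R^CL^{-1/2}$, up to the contribution of negligible events. As $\EE_t\sum a_{ij}\leq CL^3$ by Lemma~\ref{LLN}, inequality~\eqref{basic} gives $\int_0^T|\EE_t\mc S\mc G|\dd t\leq R^CL^{1/2}$. Therefore
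\[ \int_0^T\EE_t\mc A\mc G\dd t=o(L). \]
In $\mc A\mc G$, the term containing $\mc A[\phi]_x$ contributes $o(L)$ by~\eqref{meso2}. So does the motion of the fast particles in $\mc A(\chi\mathsf c')$, by Lemma~\ref{fast}. What remains is $\int[\psi\mc A\mathsf c']_x[\phi]_x\dd x$. By~\eqref{meso1}, its expectation differs from that of $\int[\psi\mathsf c]_x[\phi]_x\dd x$ by at most $C\sigma(\mathsf c-\mc A\mathsf c')L+o(L)$, with $C$ independent of $n$. Let $n\to\infty$.
\end{proof}

\subsection{The equation for the limit flow}

Proposition~\ref{multi} says nothing about functions of the positions alone. So we may only use test functions $g$ such that $\mc Ag$ has zero mean given the positions.

\begin{Def}\label{tests}
A \emph{test kernel} of order $k\geq2$ is a function $\varphi$ of $(\xx,\vv)\in\RR^{3k}\times\RR^{3k}$ of one of the forms
\[ \text{(I)}\quad K(\xx)P(\vv),\qquad\qquad\text{(II)}\quad(\vv_q\partial_{q'}-\vv_{q'}\partial_q)K(\xx). \]
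Here $K\in C_c^\infty$ has zero integral in each $x_j$, $P$ is a Hermite polynomial of total degree different from $1$, and $q,q'\in\{1,\dots,3k\}$. A test kernel of order $1$ is a product $K(x)P(v)$, with $K\in C_c^\infty$ arbitrary and $P$ a Hermite polynomial of degree at least $2$.

We put $g_\varphi=\sum_\ii\varphi(z_\ii)$. We denote by $\nabla g_\varphi\in\mc H$ the flow $\int\nabla_{ij}\tau_xg_\varphi\dd x$.
\end{Def}

\begin{Pro}\label{equation}
For every test kernel, $\mc T_\psi(\mc Ag_\varphi)=\la\xi^\psi,\nabla g_\varphi\ra$.
\end{Pro}
\begin{proof}
Let $g^\chi$ be obtained from $g_\varphi$ by replacing $K(x_\ii)$ by $\chi K(x_\ii)$, with $r_0$ large. In type (II) the cutoff is put \emph{under} the derivatives. Then $\mc Ag^\chi$ has zero mean given the positions. In type (I) this is because $P$ is orthogonal to linear functions. In type (II) the mean is $\sum_\ii(\partial_q\partial_{q'}-\partial_{q'}\partial_q)(\chi K)=0$.

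Let $g^L$ be obtained from $g^\chi$ by dropping the tuples which contain a fast particle. Then $|g^L|\leq R^C$. Expand $\mc Ag^\chi$ in Hermite polynomials, particle by particle. There is no constant term, so $\mc Ag^L$ is equivalent to a finite sum of truncations of elementary observables, and these observables add up to $\mc Ag_\varphi$. Each of them is either zero or of the form
\[ \sum_\ii\widetilde K(x_{i_1},\dots,x_{i_k})\,\phi_1(v_{i_1})\cdots\phi_m(v_{i_m}),\qquad1\leq m\leq k, \]
where $\widetilde K$ is a derivative of $K$, up to the order of the variables. Thus $\widetilde K$ has zero integral in each variable, and $\EE\mathsf c=0$. The terms $\mc Q$ of Proposition~\ref{multi} vanish for $m\geq2$, and are covered by Lemma~\ref{disp} for $m=1$. Hence $\mc I_L(\mc Ag^L)\to\mc T_\psi(\mc Ag_\varphi)$.

Now let $\mc G=\int\psi\,\tau_xg^L\dd x$. Dynkin's formula gives
\[ L^{-1}\int_0^T\EE_t\mc L\mc G\dd t=L^{-3}\Big(\EE_T\mc G-\EE_0\mc G-\int_0^T\EE_t\partial_t\mc G\dd t\Big), \]
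which tends to $0$ by Lemma~\ref{LLN}. The flow $\nabla_{ij}\mc G$ is tame, converges to $\psi\otimes\nabla g_\varphi$, and has divergence $-\mc S\mc G$. We conclude by Proposition~\ref{limit}.
\end{proof}

\subsection{Strain and stress}

\begin{Pro}\label{stress}
\begin{enumerate}
\item For $q,q'\in\{1,2,3\}$,
\[ \mc T_\psi\Big(\sum_i\partial_{q'}K_0(x_i)\,v_{i,q}\Big)=\iint u_q\,\partial_{q'}\psi . \]
\item Let $\Gamma$ be a symmetric traceless matrix and $J=\sum_iK_0(x_i)\,v_i\cdot\Gamma v_i$. Then $\mc T_\psi(J)$ exists and, with $C$ independent of $\psi$,
\begin{multline*}
\Big|L^{-1}\int_0^T\EE_t\sum_i\psi(t,x_i/L)\,v_i\cdot\Gamma v_i\dd t-\mc T_\psi(J)-\iint\psi\,U\cdot\Gamma(2u-U)\Big|\\
\leq C\int_0^T\|\psi(t)\|_\infty h_L(t)\dd t+o(1).
\end{multline*}
\end{enumerate}
\end{Pro}
\begin{proof}
The observable $w$ in the first point is elementary. By the second bound of Lemma~\ref{crowd}, truncating it changes $\mc I_L(w)$ by $o(1)$. So $\mc I_L(w)\to\mc T_\psi(w)$, by Proposition~\ref{multi} and Lemma~\ref{disp}. On the other hand, an integration by parts in $x$ shows that $\mc I_L(w)\to\iint u_q\partial_{q'}\psi$.

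We turn to the second point. As $K_0$ is even, $\int\psi\,K_0(x_i-x)\dd x=\psi(t,x_i/L)+O(L^{-2})$. The polynomial $\phi(v)=v\cdot\Gamma v$ is centered. So by Lemma~\ref{LLN} the first term in the statement is $\mc I_L(J)+o(1)$. With $K_i=K_0(x_i)$, write $J=w_0-w_1+w_2$, where
\begin{gather*}
w_0=\sum_{i<j}K_iK_j\,\phi(v_i-v_j),\qquad w_1=\sum_iK_i\Big(\sum_{j\neq i}K_j-1\Big)\phi(v_i),\\
w_2=\sum_{i\neq j}K_iK_j\,v_i\cdot\Gamma v_j .
\end{gather*}
By the third bound of Lemma~\ref{crowd}, we may multiply $J$ by the cutoff $\chi$ with an admissible error.

Since $\Gamma$ is traceless, $\Pi_{ij}\phi(v_i-v_j)=0$. Thus $w_0$ is the divergence of a local flow. So is the observable, equivalent to $\chi w_0$, in which only the pairs with $|v_i|^2+|v_j|^2\leq2R^2$ are kept. The first and last points of Proposition~\ref{limit} show that $\mc T_\psi(w_0)$ exists and is the limit of the corresponding $\mc I_L$. Here the fast particles contribute at most $R^C\sum|v_i|^2\1_{|v_i|>R}$, which Lemma~\ref{fast} also covers.

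The observable $w_1$ is elementary, and $w_2$ is a sum of elementary observables. Proposition~\ref{multi} applies, with the quadratic terms
\[ \mc Q_1=\int[\psi\mathsf c]_x[\phi]_x\dd x,\qquad\mc Q_2=\int\psi\,[v]_x\cdot\Gamma[v]_x\dd x . \]
Under $\mu_t^U$, both factors in $\mc Q_1$ have mean $o(1/L)$, while $[v]_x$ has mean $U/L+o(1/L)$. Write
\[ [v]\cdot\Gamma[v]=L^{-1}U\cdot\Gamma\big(2[v]-L^{-1}U\big)+\big([v]-L^{-1}U\big)\cdot\Gamma\big([v]-L^{-1}U\big). \]
By the last claim of Corollary~\ref{meso}, $\mc Q_1$ and the last term contribute at most $C\|\psi(t)\|_\infty Lh_L(t)+o(L)$. The remaining term gives $\iint\psi\,U\cdot\Gamma(2u-U)$ in the limit.
\end{proof}

\section{The cell problem}\label{s:cell}

\subsection{Principle of the computation of the viscosity}

Formally, $\xi^\psi$ is the gradient of a function of infinitely many particles, and Proposition~\ref{equation} says that this function is stationary. We want to show that it is determined by its growth at infinity. The natural way is to test the equation against the solution itself, so that the antisymmetric operator $\mc A$ drops out. This needs a justification, because the Dirichlet form gives no control of $\mc A$. We use the Poisson chaos expansion, which commutes with $\mc A$.

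We recall the facts we need from~\cite[Ch.~18]{LP}. Let $D_zG(\eta)=G(\eta\cup\{z\})-G(\eta)$. The \emph{kernels} of $G\in L^2(\mu)$ are the symmetric functions $G_k=\EE D_{z_1}\cdots D_{z_k}G$. One has $\EE G^2=\sum_k\|G_k\|_2^2/k!$. If $\varphi$ has zero $\mm$-integral in each of its $k$ variables, then
\begin{equation}\label{chaos}
\EE\Big[G\sum_\ii\varphi(z_\ii)\Big]=\int G_k\,\varphi\dd\mm^k .
\end{equation}
A flow $\zeta\in\mc H$ is a function of the pair $(z_1,z_2)$ and of the rest of the configuration. Expanding in the latter gives kernels $\zeta_k(z_1,\dots,z_{k+2})$. By Mecke's formula,
\[ \|\zeta\|^2=\sum_{k\geq0}\|\zeta_k\|^2,\qquad\|\zeta_k\|^2=\frac1{2\,k!}\int^*a(x_1-x_2)\,\zeta_k^2 . \]
Here $\int^*$ is the integral against $\mm$ in all variables, with $x_1$ restricted to $Q_1$.

For a symmetric function $g$ of $k$ variables, put
\[ \alpha g=\nabla_{12}\big[g(z_1,z_3,\dots,z_{k+1})+g(z_2,z_3,\dots,z_{k+1})\big],\qquad\beta g=\nabla_{12}\,g . \]
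The flow $\nabla_{ij}G$ has kernels $\alpha G_{k+1}+\beta G_{k+2}$.

Let $g^{(j)}=g-\int gM(v_j)\dd v_j$. The next two inequalities hold with all variables frozen except $v_1,v_2$, and with norms in $L^2(M\otimes M)$:
\begin{gather}
2\int\big|g^{(1)}(x_1,v,\cdot)-g^{(1)}(x_2,v,\cdot)\big|^2M(v)\dd v=\|(1-\sigma_{12})\alpha g\|^2\leq4\|\alpha g\|^2,\label{exch}\\
\|\beta g\|^2\leq\|g^{(1)}\|^2+\|g^{(2)}\|^2 .\label{contact}
\end{gather}
If $g$ has zero mean in $(v_1,\dots,v_k)$, then likewise $\|g\|^2\leq\sum_j\|g^{(j)}\|^2$ in $L^2(M^{\otimes k})$.

Let $\mc K$ be the span of the components of $v$ and of $|v|^2-3$. For a centered function $g(v)$, the spectral gap of the linearized Boltzmann operator for Maxwellian molecules~\cite{Vil} says that $\|\alpha g\|\geq c\operatorname{dist}(g,\mc K)$. Together with~\eqref{exch} it gives, for $g(x,v)$ centered in $v$,
\begin{equation}\label{coerc}
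\inf_{\kappa\in\mc K}\int_{x\in Q_n}|g-\kappa|^2\dd\mm\leq C_n\int_{x_1,x_2\in Q_n}|\alpha g|^2\dd\mm^2 .
\end{equation}

\begin{Def}\label{corrector}
A \emph{corrector} is a sequence of symmetric, locally square integrable functions $g_k(z_1,\dots,z_k)$, $k\geq1$, with the following properties.
\begin{enumerate}
\item[(C1)] $g_1(x,v)=x\cdot b(v)+g^0(v)$, where $b(v)=B^{\mathsf T}v+(|v|^2-3)\theta$ for a matrix $B$ and a vector $\theta$, and $g^0\in L^2(M)$ is orthogonal to $1$ and to $\mc K$. We call $b=(B,\theta)$ the \emph{slope}.
\item[(C2)] For $k\geq2$, $g_k$ is translation invariant and has zero mean in $(v_1,\dots,v_k)$. There is a summable sequence $(\epsilon_k)$ such that
\[ \frac1{(k-2)!}\int^*\1_{|x_1-x_2|\leq\rho}\,|g_k^{(1)}|^2\leq k^2\epsilon_k\,\rho^{p/2}\qquad(k\geq2,\ \rho\geq1). \]
\item[(C3)] The functions $\xi_k=\alpha g_{k+1}+\beta g_{k+2}$, $k\geq0$, are the kernels of some $\xi\in\mc H$, the \emph{flow} of the corrector.
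\item[(C4)] $\int g_k\,\mc A\varphi\dd\mm^k=\la\xi,\nabla g_\varphi\ra$ for every test kernel $\varphi$ of any order $k$.
\end{enumerate}
\end{Def}
The correctors form a vector space, which depends only on $a$, and on which $O(3)$ acts.

\subsection{From the limit flow to a corrector}

\begin{Pro}\label{iscorr}
For every $\psi$, $\xi^\psi$ is the flow of a corrector. For the two one-particle observables $\sum_i\varphi(z_i)$ of Proposition~\ref{stress}, $\mc T_\psi$ takes the value $\int g_1\varphi\dd\mm$.
\end{Pro}
\begin{proof}
\emph{Step 1: an inequality in a cube.} The Dirichlet form controls only the sums $\alpha G_k+\beta G_{k+1}$. We separate the two terms by looking at distant pairs, for which the second one is small.

Let $G=G^\ell$ and $n=2\ell$. Let $\mc E_k$ be the contribution to $\mc E_{Q_n}(G)$ of the kernel $\alpha G_{k+1}+\beta G_{k+2}$. By~\eqref{Gbounds}, $\sum_k\mc E_k\leq Cn^3$. In this step $\rho$ and $\rho'$ are powers of two. Let $\mathsf A_\rho$ average the variable $x_1$ over the dyadic subcubes of $Q_n$ of side $\rho$, with $\mathsf A_\rho=0$ for $\rho>n$. Set
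\[ Y_k(\rho)=\frac{\|(1-\mathsf A_\rho)G_k^{(1)}\|_2^2}{(k-1)!},\qquad V_k(\rho)=\frac{\|\1_{|x_1-x_2|\leq2\rho}\,G_k^{(1)}\|_2^2}{(k-2)!}. \]
The function $Y_k$ is nondecreasing, and is bounded by $k\|G\|_2^2\leq Ckn^p$.

Integrate \eqref{exch} and~\eqref{contact} over the pairs $x_1,x_2$ which lie in a common subcube of side $\rho\leq n$. On these pairs $a\geq c\rho^{-p}$, so
\begin{equation}\label{rec1}
Y_k(\rho)\leq C\rho^{p-3}\mc E_{k-1}+C\rho^{-3}V_{k+1}(\rho).
\end{equation}
Next, write $1=(1-\mathsf A_\rho)+\sum_{\rho'>\rho}(\mathsf A_{\rho'/2}-\mathsf A_{\rho'})$. A function of $x_1$ which is constant on the cubes of side $\rho'/2$ has at most a fraction $C(\rho/\rho')^3$ of its squared norm in a given ball of radius $2\rho$. Hence
\begin{equation}\label{rec2}
V_k(\rho)^{1/2}\leq Ck^{1/2}\sum_{\rho'\geq\rho}(\rho/\rho')^{3/2}\,Y_k(\rho')^{1/2}.
\end{equation}
The constants in \eqref{rec1} and~\eqref{rec2} do not depend on $k$.

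Let $\rho_k$ be the least power of two with $\rho_k^3\geq Ak$, where $A$ is a large constant. Set
\[ Z_k=\sup_{\rho\geq\rho_k}\rho^{-p/2}Y_k(\rho). \]
Recall that $p-3<p/2<3$. Since $\rho_{k+1}\leq2\rho_k$, inequality~\eqref{rec2} gives $V_{k+1}(\rho)\leq Ck\rho^{p/2}Z_{k+1}$ for $\rho\geq\rho_k$. Insert this in~\eqref{rec1} when $\rho\leq n$, and use $Y_k\leq Ckn^p$ when $\rho>n$. For $A$ large enough we obtain
\[ Z_k\leq C\mc E_{k-1}+\tfrac12Z_{k+1}+Ckn^{p/2}. \]
As $Z_k\leq Ckn^p$, this can be iterated:
\[ Z_k\leq C\sum_{j\geq0}2^{-j}\mc E_{k-1+j}+Ckn^{p/2}. \]
Along a subsequence of $\ell$, each $n^{-3}Z_k$ converges. Since $p/2<3$, Fatou's lemma shows that the limits are summable in $k$. Finally, \eqref{rec2} gives, for all $\rho\geq1$,
\begin{equation}\label{Vk}
V_k(\rho)\leq Ck\max(\rho,\rho_k)^{p/2}Z_k\leq Ck^2\rho^{p/2}Z_k .
\end{equation}

\emph{Step 2: the limit.} Let $g_k^\ell=\ell^{-3}\int_{Q_\ell}G^\ell_k(\cdot+y)\dd y$, all the positions being shifted by $y$. By~\eqref{chaos}, $\mc T_\psi(\sum_\ii\varphi(z_\ii))=\lim_\ell\int g_k^\ell\varphi\dd\mm^k$ for all the kernels $\varphi$ that concern us.

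The function $G^\ell$ has zero mean given the positions, so its kernels have zero mean in the velocities. For $k\geq2$, \eqref{Vk} and Jensen's inequality show that $g_k^\ell$ is bounded in $L^2_{\rm loc}$. They also show that a fixed translation changes $g^\ell_k$ by $O(\ell^{-1/2})$ in $L^2_{\rm loc}$. Along a further subsequence, the $g_k^\ell$ converge weakly to kernels $g_k$ which satisfy (C2).

By the last point of Proposition~\ref{limit}, the kernels of $\nabla_{ij}G_\Lambda^\psi$ are the restrictions to $\Lambda$ of those of $\xi^\psi$. The indicator in the definition of $G^\ell$ removes an event of probability $e^{-c\ell^3}$. So $\alpha g^\ell_{k+1}+\beta g^\ell_{k+2}\to\xi_k^\psi$ weakly in $L^2_{\rm loc}$.

For $k=0$, this and~\eqref{coerc} show that $g_1^\ell$ converges weakly, modulo $\mc K$, to some $g_1$ with $\alpha g_1=\xi^\psi_0-\beta g_2$. The right-hand side is translation invariant. By~\eqref{coerc} again, $g_1(\cdot+y)-g_1$ belongs to $\mc K$. It is additive and continuous in $y$, hence linear. Subtracting an element of $\mc K$ from $g_1$ gives (C1) and (C3).

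The one-particle kernels in Propositions \ref{equation} and~\ref{stress} are orthogonal to $\mc K$, so the ambiguity modulo $\mc K$ does not affect them. Thus (C4) is Proposition~\ref{equation}, and the last claim holds.
\end{proof}

\subsection{Uniqueness}

For a corrector $\mathbf g$ and a slope $b'$, define
\begin{equation}\label{defB}
\mc B(\mathbf g,b')=\big\la\xi_0,\alpha(x\cdot b')\big\ra-\int g^0(v)\,v\cdot b'(v)\,M(v)\dd v .
\end{equation}
Up to sign, the two terms are the collisional and kinetic currents of momentum and energy, tested against $b'$.

\begin{Thm}\label{unique}
A corrector $\mathbf g$ with slope $b$ and flow $\xi$ satisfies $\|\xi\|^2=\mc B(\mathbf g,b)$. Moreover, $\xi=0$ implies $g_1=0$.
\end{Thm}
\begin{proof}
\emph{Step 1: a regularized identity.} Fix $k\geq2$. We work with translation invariant symmetric kernels, with the scalar product $(g,g')=\frac1{k!}\int^*gg'$. The operators $\alpha$ and $\beta$ are bounded on this Hilbert space. So there is a square integrable kernel $s$ such that
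\[ (s,\gamma)=\la\xi_{k-1},\alpha\gamma\ra+\la\xi_{k-2},\beta\gamma\ra\qquad\text{for all }\gamma. \]
It has zero mean in the velocities, since $\alpha$ and $\beta$ kill functions of the positions. Condition (C4) reads $\int g_k\,\mc A\varphi\dd\mm^k=\int s\,\varphi\dd\mm^k$.

Let $K_\delta=\delta^{-3}K_0(\cdot/\delta)$. Let $\Theta$ be the convolution with $K_\delta-K_{1/\delta}$ in each of the $k$ positions. By (C2) and~\eqref{contact}, for every $j\geq2$,
\begin{equation}\label{betak}
\|\beta g_j\|^2\leq\frac1{(j-2)!}\int^*a(x_1-x_2)|g_j^{(1)}|^2\leq Cj^2\epsilon_j .
\end{equation}
So $\alpha g_k=\xi_{k-1}-\beta g_{k+1}$ has finite norm. By~\eqref{exch}, and because $K_\delta-K_{1/\delta}$ has zero integral, $\Theta g_k^{(1)}$ is square integrable. By symmetry, so is $\gamma=\Theta g_k$.

For \emph{any} $K\in C_c^\infty(\RR^{3k})$, the function $\Theta K$ has zero integral in each variable. So $\int\gamma\,\mc A\varphi\dd\mm^k=\int(\Theta s)\varphi\dd\mm^k$ for all $\varphi$ of type (I) or (II), without condition on $K$. Take the Fourier transform in the positions, modulo common translations. For almost every frequency $\kk\neq0$, the function of $\vv$
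\[ \widehat{\Theta s}+i(\kk\cdot\vv)\hat\gamma \]
is orthogonal to the Hermite polynomials of degree different from $1$, and to all the functions $\vv_q\kk_{q'}-\vv_{q'}\kk_q$. It lies in $L^{3/2}(M^{\otimes k})$, where it is determined by its Hermite coefficients. Therefore, for some number $\lambda(\kk)$,
\begin{equation}\label{pressure}
\widehat{\Theta s}+i(\kk\cdot\vv)\hat\gamma=\lambda(\kk)\,\kk\cdot\vv .
\end{equation}
The unknown $\lambda$ is the price of having fewer test functions, like the pressure in~\eqref{NS}. It does no work: integrating~\eqref{pressure} in $\vv$ shows that $\hat\gamma$ is orthogonal to $\kk\cdot\vv$. Also $(\kk\cdot\vv)\hat\gamma\in L^2(M^{\otimes k})$ by~\eqref{pressure}. Multiply~\eqref{pressure} by the conjugate of $\hat\gamma$, integrate in $\vv$, take the real part, and integrate in $\kk$. We get $(\Theta s,\gamma)=0$, that is,
\begin{equation}\label{levelk}
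\la\xi_{k-1},\alpha\Theta^2g_k\ra+\la\xi_{k-2},\beta\Theta^2g_k\ra=0 .
\end{equation}

\emph{Step 2: letting $\delta\to0$.} The kernel $\alpha\Theta^2g_k$ is obtained from $\alpha g_k$ by the same convolutions, the first of which now shifts $x_1$ and $x_2$ together. Since $k\geq2$, these act as bounded Fourier multipliers which tend to $1$ almost everywhere. So $\alpha\Theta^2g_k\to\alpha g_k$.

For $\beta$, by~\eqref{betak} it is enough to show that $\Theta^2g_k^{(1)}\to g_k^{(1)}$ for the squared norm $\int^*a(x_1-x_2)|\cdot|^2$. Expand $\Theta^2$ into three kinds of terms.
\begin{itemize}
\item The term which contains only $K_\delta$ converges to $g_k^{(1)}$.
\item A term which contains $K_{1/\delta}$, but only in variables $x_j$ with $j\geq3$, tends to $0$. Indeed $g_k^{(1)}$ is square integrable in these variables.
\item A term which contains $K_{1/\delta}$ in $x_1$ or $x_2$ shifts $x_1-x_2$ by a random vector of size $O(1/\delta)$ and density $O(\delta^3)$. By Jensen's inequality and (C2), its squared norm is at most
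\[ C\int^*\Big(\delta^3\1_{|x_1-x_2|\leq C/\delta}+|x_1-x_2|^{-p}\1_{|x_1-x_2|>C/\delta}\Big)|g_k^{(1)}|^2\leq C_k\,\delta^{3-p/2}. \]
\end{itemize}
So $\beta\Theta^2g_k\to\beta g_k$, and \eqref{levelk} holds without $\Theta^2$.

\emph{Step 3: summing over $k$.} We have $\|\xi_k\|^2=\la\xi_k,\alpha g_{k+1}\ra+\la\xi_k,\beta g_{k+2}\ra$. By Step~2 the sum telescopes:
\[ \sum_{k=0}^n\|\xi_k\|^2=\la\xi_0,\alpha g_1\ra+\la\xi_n,\beta g_{n+2}\ra . \]
By~\eqref{betak}, the last term is $O\big(n\,\epsilon_{n+2}^{1/2}\|\xi_n\|\big)$. The sequence $\epsilon_{n+2}^{1/2}\|\xi_n\|$ is summable, so this term tends to $0$ along a subsequence. Thus $\|\xi\|^2=\la\xi_0,\alpha g_1\ra$.

At order $1$, condition (C4) says that
\begin{equation}\label{level1}
\la\xi_0,\alpha P\ra=-\int P(v)\,v\cdot b(v)\,M(v)\dd v
\end{equation}
for the Hermite polynomials $P$ of degree at least $2$. By density it holds for $P=g^0$. This gives $\|\xi\|^2=\mc B(\mathbf g,b)$.

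Finally, suppose that $\xi=0$. For $k=2$, \eqref{pressure} shows that $\hat\gamma$ does not depend on $\vv$. As it has zero mean, $\Theta g_2=0$. By Step~2, $\beta g_2=0$. So $\alpha g_1=0$, and $g_1=0$ by \eqref{coerc} and (C1).
\end{proof}

\subsection{The viscosity}

Taking $P=|v|^2-3$ in~\eqref{level1} shows that $\tr B=0$ for every corrector. Let $B^s$ and $B^a$ be the symmetric and antisymmetric parts of $B$.

\begin{Cor}\label{visc}
The flows of correctors form a finite-dimensional space $\Xi\subset\mc H$. The slope and $g^0$ are linear functions of the flow. There are $\nu_1,\nu_2,\nu_3>0$, depending only on $a$, such that for every corrector of slope $(B,\theta)$, and every $b'=(B',\theta')$ with $\tr B'=0$,
\begin{equation}\label{iso}
\mc B(\mathbf g,b')=2\nu_1\,B^s\!:\!B'^s+2\nu_2\,B^a\!:\!B'^a+\nu_3\,\theta\cdot\theta' .
\end{equation}
\end{Cor}
\begin{proof}
By Theorem~\ref{unique}, $b=0$ implies $\xi=0$, and $\xi=0$ implies $g_1=0$. So the slope and the flow determine each other, and they determine $g^0$.

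The slopes of correctors form an $O(3)$-invariant subspace of the sum of three spaces: traceless symmetric matrices, antisymmetric matrices, and vectors. These are absolutely irreducible and pairwise inequivalent representations of $O(3)$. So the subspace is the sum of some of them, and the invariant form $\mc B$ has the shape~\eqref{iso} by Schur's lemma. For a component which occurs, $\nu_i>0$ because $\mc B(\mathbf g,b)=\|\xi\|^2$. For one which does not, put $\nu_i=1$. We shall see that the first two do occur.
\end{proof}

\begin{Def}\label{defnu}
The \emph{viscosity} of the gas is $\nu=\nu_1+\nu_2$.
\end{Def}

\section{Discussion}\label{s:disc}

\subsection{The synthetic result}

\begin{Thm}\label{main}
Let $a$ satisfy~\eqref{hyp-a}, and let $\nu$ be the constant of Definition~\ref{defnu}. Let $U$ be a smooth solution of the Navier--Stokes equations~\eqref{NS} on $[0,T]\times\TT$. Start the gas~\eqref{gen} on $\TT_L$ from the law $\mu_0^U$. Then, for every $t\in[0,T]$,
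\begin{equation}\label{conv1}
\lim_{L\to\infty}L^{-1}H(\PP_t\,|\,\mu_t^U)=0 .
\end{equation}
Consequently, for every continuous vector field $\varphi$ on $\TT$,
\begin{equation}\label{conv2}
L^{-2}\sum_i\varphi\big(x_i(L^2t)/L\big)\cdot v_i(L^2t)\longrightarrow\int_\TT\varphi\cdot U(t)\qquad\text{in }L^1 .
\end{equation}
Moreover, there is a corrector whose slope is the unit shear $B=e_1\otimes e_2$, $\theta=0$. Its flow $\xi_{\rm shear}$ is unique, and
\begin{equation}\label{nubound}
\nu=\|\xi_{\rm shear}\|^2>\frac2{\int a}.
\end{equation}
\end{Thm}
\begin{proof}
It is enough to prove~\eqref{conv1} for $t=T$, and along the subsequence fixed in Section~\ref{s:flows}.

By Proposition~\ref{iscorr}, $\xi^\psi\in\Xi$ for all $\psi$. So $\xi(t,x)\in\Xi$ for almost every $(t,x)$. Let $\mathbf g(t,x)$ be a corresponding corrector, with slope $(B,\theta)(t,x)$. The first point of Proposition~\ref{stress} reads $-\iint\psi B_{qq'}=\iint u_q\partial_{q'}\psi$. Hence $\nabla u=B\in L^2$ and $\dv u=0$. For divergence-free fields on $\TT$, the symmetric and antisymmetric parts of the gradients each give half of $\int\nabla u:\nabla U$. By Theorem~\ref{unique} and~\eqref{iso}, for almost every $t$,
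\begin{equation}\label{two}
\int_\TT\|\xi\|^2\geq\nu\int_\TT|\nabla u|^2,\qquad\int_\TT\mc B\big(\mathbf g,(\nabla U,0)\big)=\nu\int_\TT\nabla u:\nabla U .
\end{equation}

Let $\vartheta(t)=e^{-\lambda t}$, with $\lambda>0$ to be chosen. Use \eqref{hL}, \eqref{Hthm}, the energy identity for $U$, and $h_L(0)=0$. They give
\begin{multline}\label{gron}
\vartheta(T)h_L(T)+\lambda\int_0^T\vartheta h_L\dd t\leq-4L\int_0^T\vartheta\,\mc E(f_t)\dd t\\
-\int_0^T\vartheta\,\frac{\mathrm d}{\mathrm dt}\big[u_t^L(U(t))\big]\dd t-\nu\iint\vartheta|\nabla U|^2+o(1).
\end{multline}
By~\eqref{gen},
\[ \frac{\mathrm d}{\mathrm dt}\big[u_t^L(U(t))\big]=u_t^L(\partial_tU)+L^{-1}\EE_t\sum_iv_i\cdot\nabla U(t,x_i/L)\,v_i-L^{-1}\EE_t\dv\zeta^L, \]
where $\zeta^L_{ij}=\frac L2\big(U(t,x_i/L)-U(t,x_j/L)\big)\cdot(v_i-v_j)$. This flow is tame. It converges to $\alpha(x\cdot b')$, with $b'=(\nabla U,0)$, so Proposition~\ref{limit} applies to the last term. For the middle term, expand $\vartheta(\nabla U)^s$ on a basis of traceless symmetric matrices, and use Propositions \ref{stress} and~\ref{iscorr}.

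In view of \eqref{defB} and~\eqref{two}, the integral $\int\vartheta\frac{\mathrm d}{\mathrm dt}[u^L_t(U)]\dd t$ equals
\[ \iint\vartheta\Big(u\cdot\partial_tU+U\cdot(\nabla U)^s(2u-U)-\nu\nabla u:\nabla U\Big), \]
up to an error of at most $C_1\int\vartheta h_L\dd t+o(1)$, where $C_1$ does not depend on $\lambda$. As $u$ and $U$ are divergence-free, the first two terms integrate over $\TT$ to
\[ \int_\TT u\cdot(\partial_tU+U\cdot\nabla U)=-\nu\int_\TT\nabla u:\nabla U . \]
Take $\lambda=C_1$. By the second point of Proposition~\ref{limit} and~\eqref{two}, inequality~\eqref{gron} yields
\[ \vartheta(T)\limsup_{L\to\infty}h_L(T)\leq-\nu\iint\vartheta\,|\nabla u-\nabla U|^2\leq0 . \]
This proves~\eqref{conv1}, and also that $\nabla u=\nabla U$.

Let $Z$ be the difference between the two sides of~\eqref{conv2}. Under $\mu_t^U$, the logarithm of the expectation of $e^{\pm sLZ}$ is at most $Cs^2L$ for $0<s\leq1$. By~\eqref{ent}, $\limsup\EE_t|Z|\leq Cs$, which gives~\eqref{conv2}.

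Equation~\eqref{NS} has the smooth solution $U=e^{-4\pi^2\nu t}\sin(2\pi x_2)e_1$. For this solution we have just shown that $B=\nabla U$, a nonzero multiple of the shear. So the first two components of Corollary~\ref{visc} do occur, and \eqref{iso} gives $\nu=\|\xi_{\rm shear}\|^2$.

Finally, take a corrector with $B\neq0$ symmetric and $\theta=0$, and put $P=v\cdot Bv$ in~\eqref{level1}. We have $\int P^2M=2|B|^2$ and $\alpha P=\frac12P(v_1-v_2)$, so that $\|\alpha P\|^2=|B|^2\int a$. By the Cauchy--Schwarz inequality, $2\nu_1|B|^2=\|\xi\|^2\geq4|B|^2/\int a$. Since $\nu_2>0$, this gives~\eqref{nubound}.
\end{proof}

\begin{Rmq}
In the Boltzmann equation with the same collision rule and the same collision frequency $\int a$, the stress relaxes at rate $\frac12\int a$. So $2/\int a$ is the Chapman--Enskog viscosity. By~\eqref{nubound}, at fixed density the road through the Boltzmann equation gives a viscosity which is strictly too small.
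\end{Rmq}

\subsection{Comparison to older results}

Kac's model with positions goes back at least to Cercignani~\cite{Cer}. Its mean field limit is the Povzner equation; see Graham and M\'el\'eard~\cite{GM}. Rezakhanlou~\cite{Rez} obtained the Boltzmann equation from stochastic collisions in the Boltzmann--Grad limit. Golse and Saint-Raymond~\cite{GSR} went from the Boltzmann equation to~\eqref{NS}.

Fluid equations have been derived from particles by combining a kinetic and a hydrodynamic limit in~\cite{LaP,DELP}, and for deterministic hard spheres by Deng, Hani and Ma~\cite{DHM}. The last result concerns a much harder dynamics than ours, in a different regime. There the volume fraction tends to zero, and the inverse Knudsen number must stay below a power of $\log|\log\epsilon|$, where $\epsilon$ is the diameter. The difference between this road and a direct hydrodynamic limit is discussed by Pulvirenti and Simonella~\cite{PS}.

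At fixed density, Olla, Varadhan and Yau~\cite{OVY} derived Euler equations for a Hamiltonian system with noise and bounded velocities. Their time scale is $L$, on which viscosity is not seen. The closest results to ours are those of Esposito, Marra and Yau~\cite{EMY}, for smooth solutions, and of Quastel and Yau~\cite{QY}, for weak solutions. They derive incompressible Navier--Stokes equations from lattice gases with finitely many velocities. In those gases each particle performs a random walk, and its velocity is the drift of the walk. The Dirichlet form of the walks then controls the positions, and their analysis rests on this. In Theorem~\ref{main} the particles obey $\dot x=v$, the velocities are continuous and unbounded, the dynamics is Galilean invariant and isotropic, and the collisions are the only source of randomness. We know of no earlier derivation of~\eqref{NS} from a fixed dynamics of this kind.

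Several of our tools have a history. The relative entropy method is Yau's~\cite{Yau}. Describing the deviation from local equilibrium by a closed form comes from Varadhan's non-gradient method~\cite{Var}. Multiscale estimates in dimension three are central in~\cite{EMY,QY}. Solving the equation for the corrector along a grading by degree is an idea of Landim and Yau~\cite{LY}; see also~\cite{SVY,HTV}. The points which we believe to be new are three: the multiscale estimate with frozen positions, completed by dispersion (Proposition~\ref{multi} and Lemma~\ref{disp}); the treatment of the unknown position correlations as a pressure in~\eqref{pressure}; and the recursion \eqref{rec1}--\eqref{rec2}, which prevents dissipation from escaping to infinite degree.

\subsection{Going further}

The main restriction is the lower bound in~\eqref{hyp-a} with $p<6$. It lets two particles at distance $\ell$ exchange their velocities directly, whatever holes lie between them. The cost is a relaxation time $\ell^{p-3}$, which is smaller than the volume $\ell^3$. We expect the theorem to hold for a compactly supported $a$, but our proof does not give it.

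The argument uses compactness and gives no rate of convergence. We have not derived the equation for the temperature, nor treated weak solutions after a possible singularity. Lastly, \eqref{nubound} is formally the Green--Kubo formula, but we have not proved that the time integral of the stress autocorrelation converges.

\end{document}
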